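# Pointwise rates of convergence for maximum likelihood estimators of multivariate convex-transformed densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum likelihood estimator (MLE) of a log-concave density on $\mathbb R^d$, and more generally of an $r$-concave density with $r>-1/d$, near a point where the underlying convex function has bounded positive curvature. We show that the worst-case rate of convergence at such a point is exactly
$$n^{-2/(d+4)}\ \ (d\le3),\qquad (\log n/n)^{1/4}\ \ (d=4),\qquad n^{-1/d}\ \ (d\ge5).$$
For these models this proves a conjecture of Seregin and Wellner (2010) and identifies the logarithmic factor in dimension four. We also obtain rates for the gradient, the mode and the local supremum norm.

We then show that for $d\ge4$ the error at a fixed twice continuously differentiable density is of strictly smaller order. In these dimensions, therefore, the conjectured rates hold in the worst case only. The proofs rest on a weighted local form of the first-order condition for the MLE.

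## 1. Introduction and background

### 1.1. Log-concave and $r$-concave densities

For a decreasing function $h$, let $\mathcal P(h)$ be the class of bounded densities $h\circ g$ on $\mathbb R^d$, with $g$ closed, proper and convex. We consider
$$h(y)=(1-ry)_+^{1/r}\quad(r>-1/d,\ r\ne0),\qquad h(y)=e^{-y}\quad(r=0).\tag{1.1}$$
Then $\mathcal P(h)$ is the class of $r$-concave densities, and $r=0$ gives the log-concave class.

Seregin and Wellner (2010), cited below as SW, proved existence and consistency of the MLE in these and more general classes. They also obtained local minimax lower bounds of order $n^{-2/(d+4)}$ for estimation at a point and $n^{-1/(d+4)}$ for the mode. In their Section 2.6 they conjectured that the MLE attains the first bound for $d=2,3$, misses it by a power of $\log n$ for $d=4$, and converges at rate $n^{-1/d}$ for $d>4$.

For $d=1$ the local behavior of the log-concave MLE is well understood. Balabdaoui, Rufibach and Wellner (2009) found its limit laws at a point and at the mode, and Dümbgen and Rufibach (2009) obtained uniform rates.

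For $d\ge2$ the known rates are global. The worst-case Hellinger error is $n^{-1/(d+1)}$ up to logarithms; see Kim and Samworth (2016), Kur, Dagan and Rakhlin (2019) and, for $r$-concave classes, Han (2021). By interpolation these results give the pointwise bound $n^{-4/((d+1)(d+4))}$, again up to logarithms. We know of no better pointwise bound.

The closest work concerns least squares regression.

- Kur, Gao, Guntuboyina and Sen (2024) showed that convex least squares is suboptimal in integrated squared error for $d\ge5$.
- Wang (2026) found the exact worst-case integrated risk, which is $(\log n/n)^{1/2}$ for $d=4$, and showed that the suboptimality persists in the interior of the domain.
- Cheng and Zhang (2026) showed for $d\ge5$ that the integrated risk is $o(n^{-2/d})$ at each fixed strongly convex function with Lipschitz gradient. They found sharp exponents under more smoothness, and they identified the role of the functional $\int(\det\nabla^2g)^{1/d}$.
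- Peng (2026) obtained supremum norm rates for multivariate Lipschitz regression by local perturbation. That method goes back to Groeneboom, Jongbloed and Wellner (2001).

The results on convex regression in this list concern integrated losses. Our goal is to control the error of the MLE at a prescribed point. The difficulty is that the estimator is piecewise affine, so a local modification usually destroys convexity. We move the estimator toward the truth by a slowly varying weight, and we let the curvature of the truth absorb the derivatives of the weight. This is a version of the Caccioppoli inequality of elliptic regularity theory.

Section 2 contains the main results and the questions left open. All proofs are in Section 3.

### 1.2. Convex-transformed density estimation

Let $X_1,\dots,X_n$ be i.i.d. with law $P_0$ and density $p_0=h\circ g_0\in\mathcal P(h)$, and let $\mathbb P_n$ be their empirical measure. An MLE is a maximizer $\hat p_n=h\circ\hat g_n$ of $\mathbb P_n\log p$ over $\mathcal P(h)$. It exists almost surely for all large $n$ (SW, Theorem 2.13).

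Our upper bounds hold for every maximizer. For the lower bound we assume that, if there are several, one is selected measurably and equivariantly under translations. Any measurable rule applied to the centered sample has this property.

## 2. Main results

### 2.1. Definitions

Throughout, $h$ is given by (1.1) and $x_0\in\mathbb R^d$ is fixed. We write $B(x,t)$ for an open ball, $\preceq$ for the order on symmetric matrices, and $d_H$ for Hellinger distance. Hessians are taken in the sense of distributions.

**Definition 2.1.** For $\Lambda\ge1$, let $\mathcal P(h;\Lambda)$ be the set of $p=h\circ g\in\mathcal P(h)$ such that
$$p\ge\Lambda^{-1}\quad\text{and}\quad\Lambda^{-1}I\preceq\nabla^2g\preceq\Lambda I\qquad\text{on }B(x_0,1/\Lambda).$$
We call $p$ *regular at $x_0$* if $p(x_0)>0$, $g$ is $C^2$ near $x_0$, and $\nabla^2g(x_0)$ is positive definite.

A regular density belongs to $\mathcal P(h;\Lambda)$ for large $\Lambda$. No further condition is imposed away from $x_0$. Put
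$$\varepsilon_n=\begin{cases}n^{-2/(d+4)},&d\le3,\\(\log n/n)^{1/4},&d=4,\\n^{-1/d},&d\ge5.\end{cases}$$

### 2.2. Rates of convergence of the maximum likelihood estimators

**Theorem 2.2.** *The following hold uniformly over $p_0\in\mathcal P(h;\Lambda)$.*

1. *We have $|\hat p_n(x_0)-p_0(x_0)|=O_p(\varepsilon_n)$. All subgradients of $\hat g_n$ at $x_0$ lie within $O_p(\varepsilon_n^{1/2})$ of $\nabla g_0(x_0)$.*
2. *With probability tending to one, the supremum of $|\hat p_n-p_0|$ over $B(x_0,1/(5\Lambda))$ is at most $C(\log n/n)^{2/(d+4)}$ if $d\le3$, and at most $C\varepsilon_n$ if $d\ge4$. Here $C=C(d,r,\Lambda)$.*
3. *If $x_0$ is the mode of $p_0$, then all modes of $\hat p_n$ lie within $O_p(\varepsilon_n^{1/2})$ of $x_0$.*

*The bounds for $\hat p_n-p_0$ also hold for $\hat g_n-g_0$.*

For $d\le3$, parts 1 and 3 attain the rates in the lower bounds of SW (Theorems 2.23 and 2.26).

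### 2.3. Lower bounds

**Theorem 2.3.** *Let $p_0\in\mathcal P(h;\Lambda)$ be regular at $x_0$, and let $\Lambda'>\Lambda$. There are $c>0$ and densities $p_n\in\mathcal P(h;\Lambda')$ with $d_H(p_n,p_0)\to0$ such that, for all large $n$,*
$$\Pr\nolimits_{p_n}\big(|\hat p_n(x_0)-p_n(x_0)|\ge c\,\varepsilon_n\big)\ge c.$$

A kernel estimator attains the rate $n^{-2/(d+4)}$ uniformly over $\mathcal P(h;\Lambda')$. Hence the MLE is minimax rate optimal at a point if and only if $d\le3$. The entropy heuristic in Section 3.5 of SW suggests the factor $(\log n)^{1/2}$ for $d=4$. The correct factor is $(\log n)^{1/4}$.

### 2.4. The error at a fixed density

**Theorem 2.4.** *Let $d\ge4$, and let $p_0$ be regular at $x_0$. For every $L<\infty$,*
$$\sup_{|x-x_0|\le L\sqrt{\varepsilon_n}}|\hat p_n(x)-p_0(x)|=o_p(\varepsilon_n).$$

In particular, $n^{1/d}\{\hat p_n(x_0)-p_0(x_0)\}\to0$ in probability for $d\ge5$. The conjecture of SW is thus true as a statement about worst-case rates, and false for $d\ge5$ as a statement about a fixed regular density. Theorem 2.4 is a pointwise counterpart, for the MLE and including $d=4$, of the integrated bound of Cheng and Zhang (2026).

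### 2.5. Open questions

The family (1.1) contains both decreasing examples of SW, but their conjecture is phrased for general monotone $h$. We use the fact that $\mathcal P(h)$ is generated by a family closed under multiplication by constants. Without this, the first-order condition contains a Lagrange multiplier that depends on the whole sample, and we have not bounded it. We also do not treat increasing $h$, the limit law for $d=2,3$, or the exact order of the error in Theorem 2.4 under extra smoothness.

## 3. Proofs

Take $x_0=0$ and set
$$a=\frac1{5\Lambda},\quad u=\hat g_n-g_0,\quad\hat b=1-r\hat g_n,\quad\xi_n=\mathbb P_n-P_0,\quad q(x)=(1+|x|^2)^{1/2}.$$
We set $g=+\infty$ outside the support of $h\circ g$. We write $A:M=\operatorname{tr}(AM)$ and $v\odot w=vw^T+wv^T$. The Lebesgue measure of a set $E$ is $|E|$. Unless stated otherwise, constants depend only on $d,r,\Lambda$. Outer probability is used where needed.

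### 3.1. Preliminaries

If $\nabla^2f\succeq-\Lambda I$ on $B(x,t)$, then convexity of $f+\Lambda|\cdot|^2/2$ gives, for every subgradient,
$$|\nabla f(x)|\le2t^{-1}\sup_{B(x,t)}|f|+\Lambda t/2.\tag{3.1}$$
We also use three standard facts.

**(F1)** If $\varphi$ vanishes outside a ball of radius $t$ and $\nabla^2\varphi\succeq-I$ on $\mathbb R^d$, then $|\varphi|\le Ct^2$ and $|\nabla\varphi|\le Ct$.

**(F2)** If $Q$ is a cube of side $s$ and $f$ is convex on the concentric cube $3Q$, then $|f-\ell|\le Cs^{2-d}(\Delta f)(3Q)$ on $2Q$ for some affine $\ell$. This follows from Poincaré's inequality and the interior bound for a convex function by its $L_1$ norm (Evans and Gariepy, 1992, Section 6.3).

**(F3)** Suppose convex functions converge on a dense subset of an open convex set to a finite convex function $f$. Then they converge locally uniformly. If $f$ is differentiable at $z$ and $z_n\to z$, their subgradients at $z_n$ converge to $\nabla f(z)$ (Rockafellar, 1970, Theorems 10.8 and 24.5).

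The MLE is supported on the convex hull $C_n$ of the sample, since otherwise restriction and renormalization would increase the likelihood. On $C_n$ the function $\hat b=\hat p_n^{\,r}$ is bounded away from $0$ and $\infty$.

Let $w$ be continuous, and suppose $\hat g_n+tw$ is convex for small $t>0$. Then $h(\hat g_n+tw)$, after normalization, belongs to $\mathcal P(h)$. Since $h'/h=-1/(1-ry)$, differentiating its log-likelihood at $t=0$ gives
$$\mathbb P_n(w/\hat b)-\int(w/\hat b)\,\hat p_n\ge0.\tag{3.2}$$

**Lemma 3.1.** *Fix $\kappa\in(0,1/d)$, with $\kappa=-r$ if $r<0$. Let $p=h\circ g\in\mathcal P(h)$ and $m=\sup p$.*

1. *For $0<t\le m$, we have $|\{p\ge t\}|\le Cm^{\kappa d-1}t^{-\kappa d}$.*
2. *If $p\ge c_0$ on $B(0,c_0)$, then $p\le C$ and $g(x)\ge|x|/C-C$, where $C$ also depends on $c_0$.*

*Proof.* The function $p^{-\kappa}$ is convex. Contracting $\{p\ge t\}$ toward a mode by the factor $(t/m)^\kappa$ maps it into $\{p^{-\kappa}\le2m^{-\kappa}\}$, whose volume is at most $2^{1/\kappa}/m$. This proves part 1, and taking $t=c_0$ bounds $m$ in part 2.

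The convex set $\{p\ge c_0/2\}$ contains $B(0,c_0)$ and has volume at most $2/c_0$. It therefore lies in a ball of radius $C$. Outside that ball $g\ge g(0)+c$, and linear growth follows by convexity. ∎

The next lemma is a uniform version of the consistency theorem of SW. The argument follows theirs and that of Pal, Woodroofe and Meyer (2007).

**Lemma 3.2.** *Let $\Omega_n(\delta)$ be the event that every MLE satisfies $|u|\le\delta$ on $\bar B(0,4a)$ and $\mathbb P_n(q/\hat b)\le C$. For a suitable $C$ and every $\delta>0$, its probability tends to one uniformly over $\mathcal P(h;\Lambda)$.*

*Proof.* Lemma 3.1 gives $p_0(x)\le C(1+|x|)^{-1/\kappa}$. Hence $P_0(p_0^{-\alpha})\le C$ for some $\alpha\in(0,1/2]$, and $\log p_0$ has bounded second moment.

Let $\Delta_n$ be the supremum of $|\xi_n(E)|$ over convex sets $E$. The convex subsets of a ball are covered by finitely many brackets of arbitrarily small volume (Dudley, 1999, Section 8.4). Therefore $\Delta_n\to0$ in probability, uniformly over the class.

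Put $m=\sup\hat p_n$ and $\beta=(1-\kappa d)/(2\kappa d)$, and suppose $m\ge1$. By Lemma 3.1, $\pi=\mathbb P_n(\hat p_n\ge m^{-\beta})$ is at most $\Delta_n+Cm^{-(1-\kappa d)/2}$. Also
$$\mathbb P_n\log p_0\le\mathbb P_n\log\hat p_n\le\{\pi-\beta(1-\pi)\}\log m.$$
Hence $m\le C$ with probability tending to one.

Fix $\tau>0$. Integrating over the convex superlevel sets of $\hat p_n$ gives
$$0\le\mathbb P_n\log\frac{\hat p_n+\tau}{p_0}\le P_0\log\frac{\hat p_n+\tau}{p_0}+\Delta_n\log(1+m/\tau)+|\xi_n\log p_0|.$$
Using $\log x\le2(\sqrt x-1)$, the first term on the right is at most
$$2P_0\Big(\sqrt{\hat p_n/p_0}+\sqrt{\tau/(p_0+\tau)}-1\Big)+P_0\log(1+\tau/p_0)\le-2d_H^2(\hat p_n,p_0)+C\tau^\alpha.$$
Thus $d_H(\hat p_n,p_0)\to0$ in probability, uniformly. The functions $g_0$ form a precompact family on compact subsets of $B(0,5a)$. A subsequence argument with (F3) now shows that $|u|\le\delta$ on $\bar B(0,4a)$ whenever $d_H(\hat p_n,p_0)$ is small enough.

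In particular, Lemma 3.1(2) applies to $\hat p_n$. If $r<0$, it shows that $q/\hat b$ is bounded. If $r=0$, then $\hat b=1$ and $P_0q^2\le C$, so Chebyshev's inequality applies.

If $r>0$, then $C_n\subset B(0,C)$, and (3.2) with $w=\pm1$ gives $\mathbb P_n(1/\hat b)=\int_{C_n}\hat b^{1/r-1}$. Concavity gives $c\operatorname{dist}(x,\partial C_n)\le\hat b(x)\le C$. Since $1/r-1>-1$, the integral is bounded. ∎

### 3.2. Empirical processes indexed by semiconvex functions

Let $\mathcal K$ be the class of continuous $\varphi$ that vanish outside $B(0,1)$ and satisfy $\nabla^2\varphi\succeq-I$. Put
$$\Phi(N)=N^{1/2}\ \ (d\le3),\qquad\Phi(N)=(N\log N)^{1/2}\ \ (d=4),\qquad\Phi(N)=N^{1-2/d}\ \ (d\ge5).$$
For Gaussian multipliers, the order at $d=4$ in the next lemma is due to Wang (2026), as is the use of Moreau envelopes. We give a proof for the empirical measure.

**Lemma 3.3.** *Let $Y_1,\dots,Y_n$ be i.i.d., and put $\mathbb G\varphi=\sum_i\{\varphi(Y_i)-\mathrm E\varphi(Y_i)\}$.*

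1. *If their density is at most $N/n$ on $B(0,1)$, where $N\ge2$, then $\mathrm E\sup_{\mathcal K}|\mathbb G\varphi|\le C\Phi(N)$.*
2. *If $d\ge4$, their density equals $N/n$ on $B(0,1)$, and $C\le N\le n/C$, then $\mathrm EW\ge c\Phi(N)$. Here $W$ is the supremum of $\mathbb G\varphi$ over $\varphi\in C_c^\infty(B(0,1))$ with $-I\preceq\nabla^2\varphi\preceq I$.*

*Proof.* 1. By (F1) and Bronshtein (1976), the entropy of $\mathcal K$ in supremum norm at scale $\epsilon$ is at most $C\epsilon^{-d/2}$. Choose an $N^{-2/d}$-net $T\subset\mathcal K$ with $0\in T$ and $\log\#T\le CN$. Replacing $\mathcal K$ by $T$ costs at most $CN^{1-2/d}$ in expectation.

Bernstein's inequality and generic chaining (Talagrand, 2005, Theorem 1.2.7) give
$$\mathrm E\sup_T|\mathbb G\varphi|\le C\{\sqrt N\gamma_2(T,\|\cdot\|_2)+\gamma_1(T,\|\cdot\|_\infty)\}.$$
The entropy bound gives $\gamma_j(T,\|\cdot\|_\infty)\le C\sum_{2^k\le CN}2^{k/j-2k/d}$. This suffices except for the $\gamma_2$ term when $d=4$.

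So let $d=4$. For $\varphi\in\mathcal K$, put $f=\varphi+|\cdot|^2/2$ and
$$\varphi^*(y)=\inf_x\{f(x)+|x-y|^2/2\}-|y|^2/4.$$
Then $\varphi^*$ vanishes outside $B(0,2)$ and has Hessian between $-I/2$ and $I/2$. At $y=x+\nabla f(x)$ the infimum is attained at $x$. Hence, for $\psi\in\mathcal K$,
$$(\varphi-\psi)(x)\le(\varphi^*-\psi^*)(x+\nabla f(x)).$$
The map $x\mapsto x+\nabla f(x)$ has a 1-Lipschitz left inverse, so it pushes Lebesgue measure forward to at most Lebesgue measure. Exchanging $\varphi$ and $\psi$, we get $\|\varphi-\psi\|_2^2\le2\|\varphi^*-\psi^*\|_2^2$.

By the majorizing measure theorem (Talagrand, 2005, Theorem 2.1.1), it remains to bound the expected supremum of white noise over $\{\varphi^*:\varphi\in T\}$. The Fourier coefficients of $\varphi^*$ on $[-\pi,\pi]^4$ satisfy $\sum_k(1+|k|)^4|c_k|^2\le C$. By Cauchy–Schwarz, the frequencies $|k|\le N^{1/4}$ contribute at most $C\sqrt{\log N}$. The remaining part has $L_2$ norm at most $CN^{-1/2}$, and so contributes at most $CN^{-1/2}\sqrt{\log\#T}\le C$.

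2. Let $d\ge5$. Place $cN$ disjoint balls of radius $N^{-1/d}$ in $B(0,1)$. On each, take a nonnegative smooth bump of height $cN^{-2/d}$ with Hessian norm at most one. Each ball is empty with probability at least $c$, so each bump has $\mathrm E|\mathbb G(\text{bump})|\ge cN^{-2/d}$. Adding the bumps with the best signs gives the claim.

Let $d=4$. By the Hahn–Banach theorem, there is a matrix-valued measure $\Sigma$ of total variation at most $CW$ such that $\mathbb G\varphi=\int\nabla^2\varphi:d\Sigma$ for $\varphi\in C_c^\infty(B(0,1))$. Let $k_\delta$ be a radial mollification of the Newton kernel $|x|^{-2}$ at scale $\delta=N^{-1/4}$. Let $\beta\in C_c^\infty(B(0,1))$ equal one on $B(0,1/2)$.

For $|y|<1/4$, put $\varphi_y=\beta\,k_\delta(\cdot-y)$. Then
$$\mathbb G\varphi_y=\int\nabla^2k_\delta(x-y):\beta(x)\,d\Sigma(x)+O(W).$$
The integral is a sum of second-order Riesz transforms of the mollified measure $\beta\Sigma$. These transforms are of weak type $(1,1)$ (Stein, 1970, Chapters II and III). Hence
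$$|\{y\in B(0,1/4):|\mathbb G\varphi_y|>t\}|\le CW/t.$$
On the other hand, $\mathbb G\varphi_y$ has variance of order $N\log N$, and its summands are bounded by $C\sqrt N$. Its fourth moment is thus at most $C(N\log N)^2$. The Paley–Zygmund inequality gives $\Pr(|\mathbb G\varphi_y|>c\Phi(N))\ge c$. Integrating over $y$ completes the proof. ∎

Let $D_n(z,t)$ be the supremum of $|\xi_n\varphi|$ over continuous $\varphi$ that vanish outside $B(z,t)$ and satisfy $\nabla^2\varphi\succeq-I$. Since $p_0\le C$, rescaling gives
$$\mathrm ED_n(z,t)\le Ct^2\Phi(nt^d)/n\qquad(nt^d\ge2).\tag{3.3}$$
These functions are bounded by $Ct^2$ and have variance at most $Ct^{d+4}$. By Bousquet's (2002) inequality, with probability at least $1-e^{-x}$,
$$D_n(z,t)\le2\mathrm ED_n(z,t)+Ct^2\{(t^dx/n)^{1/2}+x/n\}.$$
Take $x=C\log n$, a union bound over polynomially many balls, and use monotonicity under inclusion. With probability tending to one, uniformly over the class, all $|z|\le1$ and $n^{-3/(4d)}\le t\le8$ satisfy
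$$D_n(z,t)\le\begin{cases}Ct^{(d+4)/2}(\log n/n)^{1/2},&d\le3,\\C\varepsilon_n^2t^d,&d\ge4.\end{cases}\tag{3.4}$$

### 3.3. Proofs for the upper bounds

We work on $\Omega_n(\delta)$ with $\delta$ small. On $B(0,3a)$, the quantities $\hat b$, $1/\hat b$ and $\nabla\hat g_n$ are then bounded, and
$$u(p_0-\hat p_n)/\hat b\ge cu^2.\tag{3.5}$$
For a smooth weight $\chi\ge0$, define the bounded matrix field
$$A[\chi]=\chi\nabla^2g_0-\nabla\chi\odot\nabla u-u\nabla^2\chi,$$
so that $\nabla^2(\chi u)=\chi\nabla^2\hat g_n-A[\chi]$.

**Lemma 3.4.** *Let $\chi\ge0$ be smooth, and let $v$ be Lipschitz with Hessian bounded below. Suppose both have compact support in $B(0,3a)$. Then*
$$\nabla^2(\chi u/\hat b)\succeq-A[\chi]/\hat b-C(|\chi u|+|\nabla(\chi u)|)I.\tag{3.6}$$
*If, for some $\eta\ge0$,*
$$A[\chi]+\hat b\nabla^2v-r\nabla\hat g_n\odot\nabla v\succeq-\eta I,\tag{3.7}$$
*then $y=\chi u/\hat b-v$ satisfies*
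$$\int y\,(p_0-\hat p_n)\le-\xi_ny+C\eta.\tag{3.8}$$

*Proof.* Expand $\nabla^2(\chi u/\hat b)$ by the product rule. The coefficient of the nonnegative measure $\nabla^2\hat g_n$ is
$$\chi/\hat b+r\chi u/\hat b^2=\chi(1-rg_0)/\hat b^2\ge0.$$
The other terms are bounded below as in (3.6).

Next take $w=-\chi u+\hat bv+C\eta q$, with $C$ so large that $C\nabla^2q\succeq I$ on $B(0,4a)$. On that ball,
$$\nabla^2(\hat g_n+tw)=(1-t\chi-trv)\nabla^2\hat g_n+t\{A[\chi]+\hat b\nabla^2v-r\nabla\hat g_n\odot\nabla v+C\eta\nabla^2q\}.$$
This is nonnegative for small $t$. Off the supports of $\chi$ and $v$, the function equals $\hat g_n+tC\eta q$. It is therefore convex, and (3.2) applies. The term involving $q$ contributes at most $C\eta\,\mathbb P_n(q/\hat b)\le C'\eta$, which gives (3.8). ∎

The following deterministic statement is the key step.

**Lemma 3.5.** *There are $\theta\in(0,1/(4\Lambda)]$, $c_1>0$ and $\delta>0$ with the following property on $\Omega_n(\delta)$. If $|z|\le a$, $\rho_0>0$, and $D_n(z,t)\le c_1t^{d+4}$ for all $t\in[\rho_0,8]$, then*
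$$|u(x)|\le\theta(\rho_0^2+|x-z|^2)\qquad\text{for all }x\in B(0,4a).$$

*Proof.* We choose $\theta$ first, and then $c_1$ and $\delta$. Let $m$ be the maximum of $|u(x)|-\theta|x-z|^2$ over $\bar B(0,4a)$, attained at $x_*$. Suppose that $m>\theta\rho_0^2$. Define $\rho$ by
$$\theta\rho^2=|u(x_*)|=m+\theta|x_*-z|^2.$$
Then $\rho>\rho_0$ and $|x_*-z|\le\rho\le\sqrt{\delta/\theta}\le a/4$.

Put $s(x)=(\rho^2+|x-x_*|^2)^{1/2}$. On $B(0,4a)$ we have $|u|\le m+\theta|x-z|^2\le2\theta s^2$. Applying (3.1) with $t=\sqrt\theta\,s(x)$ gives
$$|u|\le2\theta s^2,\qquad|\nabla u|\le C\sqrt\theta\,s\qquad\text{on }B(0,3a).\tag{3.9}$$

Let $\chi_0=(\rho/s)^{d+5}$. Since $|\nabla\chi_0|\le C\chi_0/s$ and $|\nabla^2\chi_0|\le C\chi_0/s^2$, (3.9) yields
$$A[\chi_0]\succeq\chi_0(\Lambda^{-1}-C\sqrt\theta)I\succeq0$$
once $\theta$ is small. Let $\chi=\zeta\chi_0$, where $\zeta$ is a fixed smooth cutoff that equals one on $B(0,2a)$ and has compact support in $B(0,3a)$. The derivatives of $\zeta$ are supported where $s\ge a/2$. Thus (3.7) holds with $v=0$ and $\eta=C\rho^{d+5}$.

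By (3.9), $|u|\ge\theta\rho^2/2$ on a ball of radius $c\sqrt\theta\rho$ around $x_*$. So (3.5) and (3.8) give, with $c_2=c_2(\theta)>0$,
$$c_2\rho^{d+4}\le|\xi_n(\chi u/\hat b)|+C\rho^{d+5}.\tag{3.10}$$

Take a smooth partition of unity $(\beta_j)_{j\ge0}$, where $\beta_j$ is supported in $\{2^{j-1}\rho\le s\le2^{j+1}\rho\}$ and its derivatives of order $k\le2$ are $O(s^{-k})$. By (3.6) and (3.9),
$$\nabla^2(\beta_j\chi u/\hat b)\succeq-C2^{-j(d+5)}I.$$
This function vanishes outside $B(z,2^{j+2}\rho)$. It is identically zero if $2^{j+2}\rho>8$, because $s\le5a\le1$ on $B(0,3a)$. Consequently,
$$|\xi_n(\chi u/\hat b)|\le C\sum_j2^{-j(d+5)}c_1(2^{j+2}\rho)^{d+4}\le Cc_1\rho^{d+4}.$$
Now (3.10) gives $c_2\le C(c_1+\sqrt{\delta/\theta})$. This is false for small $c_1$ and $\delta$. ∎

**Proof of Theorem 2.2.** On the event (3.4), the hypothesis of Lemma 3.5 holds for all $|z|\le a$. We may take $\rho_0=C\sqrt{\varepsilon_n}$ if $d\ge4$, and $\rho_0=C(\log n/n)^{1/(d+4)}$ if $d\le3$. Setting $x=z$ proves part 2 for $u$.

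For $d\le3$ and $z=0$, take instead $\rho_0=L\sqrt{\varepsilon_n}$ with $L\ge1$. By (3.3) and Markov's inequality on dyadic radii, the hypothesis fails with probability at most
$$C\sum_{j\ge0}n^{-1/2}(2^j\rho_0)^{-(d+4)/2}\le CL^{-(d+4)/2}.$$

In every dimension, then, $|u(x)|\le\theta(\rho_0^2+|x|^2)$ on $B(0,4a)$ with $\rho_0=O_p(\sqrt{\varepsilon_n})$. Together with (3.1) for $t=\rho_0$, this proves part 1 for $u$. The bounds transfer to the densities because $h'$ is bounded on the relevant range.

If $0$ is the mode of $p_0$, then
$$\hat g_n(x)-\hat g_n(0)\ge|x|^2/(4\Lambda)-2\theta\rho_0^2>0\qquad\text{for }|x|=2\rho_0.$$
By convexity, all minimizers of $\hat g_n$ lie in $B(0,2\rho_0)$. ∎

### 3.4. A scaling limit in dimensions four and higher

Let $d\ge4$ and $R=\sqrt{\varepsilon_n}$. The true density $p_0\in\mathcal P(h;\Lambda)$ may now depend on $n$. We assume that
$$p_0(0)\to1,\qquad\nabla^2g_0(Rz)\to H(z)\ \text{ locally uniformly},\tag{3.11}$$
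with $H$ continuous. We place the samples for all $n$ on one probability space and define
$$U_n(z)=R^{-2}u(Rz),\qquad\mathcal N_n(\psi)=-R^{-d-2}\xi_n\big(\psi(\cdot/R)\big),\qquad F(A)=(\det A)^{1/d}.$$
Cubes are open and parallel to the axes. For a cube $Q$ and a positive definite matrix $A$, let
$$Z_n(Q,A)=\sup\{\mathcal N_n(\psi):\psi\in C_c(Q),\ \nabla^2\psi\succeq-A\}.$$
The appearance of $F$ through a change of variables is as in Cheng and Zhang (2026).

**Lemma 3.6.** *Every subsequence has a further subsequence and a constant $c_*>0$ such that, along it, the following hold almost surely.*

1. *For large $n$, the events $\Omega_n(\delta)$ and (3.4) hold, and $|U_n|+|\nabla U_n|\le C$ on $B(0,a/(2R))$.*
2. *$\mathcal N_n(\psi)\to0$ for every $\psi\in C_c^\infty(\mathbb R^d)$.*
3. *For all rational $Q$ and $A$, the sequence $Z_n(Q,A)$ converges, and*
$$c_*\le\frac{\lim Z_n(Q,A)}{F(A)|Q|}\le c_*+\omega_A(|Q|),$$
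*where $\omega_A(t)\to0$ as $t\to0$.*

*Proof.* Part 1 follows from Theorem 2.2(2), (3.1) and the Borel–Cantelli lemma.

Note that $nR^{d+4}\to\infty$. The variance of $\mathcal N_n(\psi)$ is $O(1/(nR^{d+4}))$. This gives part 2 for a countable $C^2$-dense family, and (3.4) extends it to all $\psi$. By (F1) and the Efron–Stein inequality, $Z_n(Q,A)$ satisfies the same variance bound. For part 3 it therefore suffices to study expectations.

Let $\delta_n=\sqrt R+\sup_{B(0,\sqrt R)}|p_0-1|$, which tends to zero. Mark each observation $X_i$ in this ball independently, with probability $(1-\delta_n)/p_0(X_i)$. The marked points have constant density $1-\delta_n$, and the others have density at most $2\delta_n$. By Lemma 3.3(1), the centered measure of the unmarked points changes $\mathrm EZ_n(Q,A)$ by $O(\sqrt{\delta_n})$. We may thus use the marked points alone.

For an open parallelepiped $E$, let $\Gamma_n(E)$ be the resulting expected supremum over $\psi\in C_c(E)$ with $\nabla^2\psi\succeq-I$. For large $n$ this set function is translation invariant. It is also monotone and superadditive, because admissible functions with disjoint supports can be added. The map $T=(A/F(A))^{1/2}$ preserves volume, so
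$$\mathrm EZ_n(Q,A)=F(A)\Gamma_n(TQ)+o(1).$$

Pass to a subsequence along which $\Gamma_n\to\Gamma$ on the countably many sets $TQ$. The limits are finite by Lemma 3.3(1). Put $c_*=\inf_Q\Gamma(Q)/|Q|$. Lemma 3.3(2), applied to the ball inscribed in $RQ$, gives $c_*>0$.

Packing $TQ$ with small cubes gives $\Gamma(TQ)\ge c_*|Q|$. Packing a fixed cube $Q_0$ with translates of $TQ$ gives
$$\limsup_{|Q|\to0}\Gamma(TQ)/|Q|\le\Gamma(Q_0)/|Q_0|.$$
Taking the infimum over $Q_0$ completes the proof. ∎

Fix a sample point at which Lemma 3.6 holds. We say that matrix fields $A_n$ converge *tamely* to $A$ if they are uniformly bounded and, for almost every $z$,
$$\lim_{t\to0}\limsup_n\sup_{|z'-z|\le t}|A_n(z')-A(z)|=0.$$
By (F3), gradients of locally uniformly convergent functions, with Hessians uniformly bounded below, converge in this sense on compact sets.

**Lemma 3.7.**

1. *Suppose $A_n\to A$ tamely on a rational cube $Q$, and $A_n\succeq\sigma I$ for some $\sigma>0$. For every $\theta\in(0,1)$, there are $\psi_n\in C_c(Q)$ such that, for large $n$, $|\psi_n|\le\theta$ and $\nabla^2\psi_n\succeq-(1-\theta)A_n$, and*
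$$\liminf\mathcal N_n(\psi_n)\ge(1-\theta)c_*\int_QF(A)-\theta.$$
2. *Suppose $V_n\to U$ locally uniformly and $\nabla^2V_n\succeq-H-o(1)I$ on compact sets. Put $\mu=H\,dz+\nabla^2U$, so that $\mu\succeq0$. For every nonnegative $\beta\in C_c^\infty$ and every positive definite matrix $M$ with $\det M=1$,*
$$\limsup\mathcal N_n(\beta V_n)\le\frac{c_*}d\int\beta\,M:d\mu.$$

*Proof.* 1. Divide $Q$ into congruent cubes $Q'$ of side $s$. On each, consider the rational positive definite matrices $A_{Q'}$ with $A_{Q'}\preceq(1-\theta)A_n$ on $Q'$ for all large $n$. Choose one for which $F(A_{Q'})$ is within $s$ of its supremum. Tame convergence and Fatou's lemma give
$$\liminf_{s\to0}\sum_{Q'}F(A_{Q'})|Q'|\ge(1-\theta)\int_QF(A).$$
Fix a small $s$, and let $\psi_n$ be the sum of near maximizers for the $Z_n(Q',A_{Q'})$. It is $O(s^2)$ by (F1), and Lemma 3.6(3) gives the claim.

2. By continuity, we may assume that $M^{-1}$ is a multiple of a rational matrix. In this part, constants may depend on $\beta$, $M$ and $U$, but not on the parameters $s$ and $L$ introduced below.

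Cover the support of $\beta$ by rational cubes $Q_j$ of small side $s$ with bounded overlap. Write $\beta=\sum_j\beta_j$, where $0\le\beta_j\in C_c^\infty(Q_j)$ and $|\nabla^k\beta_j|\le Cs^{-k}$ for $k\le2$. Put $m_j=1+s^{-d}\operatorname{tr}\mu(3Q_j)$, so that $\sum_jm_js^d\le C$. By (F2), applied to $U+\Lambda|\cdot|^2/2$, there are affine $\ell_j$ with $|U-\ell_j|\le Cs^2m_j$ on $2Q_j$.

The function $y_{n,j}=\beta_j(V_n-\ell_j)$ satisfies $\nabla^2y_{n,j}\succeq-A_{n,j}$, where
$$A_{n,j}=\beta_j(H+o(1)I)-\nabla\beta_j\odot\nabla(V_n-\ell_j)-(V_n-\ell_j)\nabla^2\beta_j.$$
By (3.1), $|A_{n,j}|\le Cm_j$ for large $n$. These fields converge tamely to $A_j=\beta_j\mu-\nabla^2\{\beta_j(U-\ell_j)\}$. In particular, $\int M:A_j=\int\beta_jM:d\mu$.

For large $L$, apply part 1 on $Q_j$ to the fields $Lm_jM^{-1}-A_{n,j}$. The resulting function $y_{n,j}+\psi_n$ is admissible for $Z_n(Q_j,Lm_jM^{-1})$. Letting $\theta\to0$ gives
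$$\limsup\mathcal N_n(y_{n,j})\le\{c_*+\omega(s^d)\}Lm_js^d-c_*\int_{Q_j}F(Lm_jM^{-1}-A_j),$$
where $\omega$ depends only on $M$ and $\omega(0+)=0$. Taylor's formula gives
$$F(Lm_jM^{-1}-A_j)\ge Lm_j-\frac{M:A_j}d-\frac{Cm_j}L.$$
Also $\mathcal N_n(\sum_j\beta_j\ell_j)\to0$ by Lemma 3.6(2). Summing over $j$, we obtain
$$\limsup\mathcal N_n(\beta V_n)\le\frac{c_*}d\int\beta\,M:d\mu+C\{L\,\omega(s^d)+L^{-1}\}.$$
Let $s\to0$ and then $L\to\infty$. ∎

By Lemma 3.6(1), the sequence $(U_n)$ is precompact for locally uniform convergence. Let $U$ be any limit point. It is bounded and Lipschitz, and $\mu=H\,dz+\nabla^2U\succeq0$. For $K\ge1$, put
$$\chi(z)=(1+|z|^2/K^2)^{-(d+5)/2},\qquad A=\chi H-\nabla\chi\odot\nabla U-U\nabla^2\chi.$$
Then $|\nabla\chi|+|\nabla^2\chi|\le C\chi/K$.

**Lemma 3.8.** *Let $K$ be large, and let $\psi\in C_c^\infty$ satisfy $\nabla^2\psi\succeq-\chi I/(4\Lambda)$. Let $M(z)$ be a bounded continuous positive definite field with $\det M=1$. Then*
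$$\int(\chi U-\psi)U+c_*\int F(A+\nabla^2\psi)\le\frac{c_*}d\int\chi\,M:d\mu.\tag{3.12}$$

*Proof.* Pass to a subsequence along which $U_n\to U$. Define $A_n$ as $A$, with $\nabla^2g_0(Rz)$ and $U_n$ in place of $H$ and $U$. For large $K$, we have $A_n\succeq\chi I/(2\Lambda)$ on $B(0,a/(2R))$, and $A_n\to A$ tamely on compact sets.

Take a rational cube $Q$ containing the support of $\psi$. Obtain $\psi_n$ from Lemma 3.7(1), applied to $A_n+\nabla^2\psi$. We use Lemma 3.4 with the weight $\zeta(x)\chi(x/R)$ and with
$$v(x)=R^2(\psi+\psi_n)(x/R).$$
Here $\zeta$ is a fixed cutoff that equals one near zero and is supported in $B(0,a/2)$.

On $RQ$ we have $\hat b\to1$ uniformly and $\nabla v=O(R)$. The left side of (3.7) is therefore at least $\theta(A_n+\nabla^2\psi)-o(1)I\succeq0$ there. Elsewhere, only the derivatives of $\zeta$ contribute negative terms. Thus (3.7) holds with $\eta=O(R^{d+5})$.

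Put $V_n(z)=U_n(z)/\hat b(Rz)$ and $\chi_n(z)=\zeta(Rz)\chi(z)$. Divide (3.8) by $R^{d+4}$. Since $h'(0)=-1$, we have $R^{-2}(p_0-\hat p_n)(Rz)\to U(z)$ locally uniformly. Outside $Q$ the integrand is nonnegative. Hence
$$\int_Q(\chi U-\psi)U-C\theta|Q|\le\limsup\mathcal N_n(\chi_nV_n)-\liminf\mathcal N_n(\psi_n).\tag{3.13}$$

By (3.6), Lemma 3.7(2) applies to $V_n$. On a large compact set, use that lemma with a fine partition of unity and with $M$ frozen on each piece.

Outside the compact set, use a partition of unity at unit scale. By (3.6), the piece of $\chi_nV_n$ near $z_j$ has Hessian at least $-C\chi(z_j)I$. By (3.4), its contribution to $\mathcal N_n$ is at most $C\chi(z_j)$. These bounds are summable, so
$$\limsup\mathcal N_n(\chi_nV_n)\le\frac{c_*}d\int\chi\,M:d\mu.$$
Insert this and Lemma 3.7(1) into (3.13). Let $\theta\to0$ and then $Q\uparrow\mathbb R^d$. ∎

### 3.5. Proofs for the lower bound and for a fixed density

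An invertible linear change of variables maps $\mathcal P(h)$ onto itself and maps MLEs to MLEs. After changing $\Lambda$, we may therefore assume that the regular density $p_0$ satisfies $p_0(0)=1$ and $\nabla^2g_0(0)=\lambda I$.

**Proof of Theorem 2.3.** Let $R=\sqrt{\varepsilon_n}$. Take $\Psi\in C_c^\infty$ with $\Psi(0)\ne0$ and with sufficiently small Hessian. Let $\tilde p_n$ be the normalization of $h(g_0+R^2\Psi(\cdot/R))$. The normalizing constant is $1+O(R^{d+2})$. For large $n$, the density $\tilde p_n$ and its translates by $O(R)$ belong, in the original coordinates, to $\mathcal P(h;\Lambda')$. They converge to $p_0$ in Hellinger distance.

If $d\le3$, then $d_H^2(\tilde p_n,p_0)=O(R^{d+4})=O(1/n)$, while $|\tilde p_n(0)-p_0(0)|\asymp\varepsilon_n$. Le Cam's two-point lemma gives the claim, with $p_n$ equal to $p_0$ or $\tilde p_n$.

Let $d\ge4$, and take $\tilde p_n$ as the true density. Then (3.11) holds with $H=\lambda I+\nabla^2\Psi$. We claim that there are $c,L>0$ such that, for all large $n$,
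$$\Pr(|U_n(z_n)|\ge c)\ge c\qquad\text{for some }|z_n|\le L.\tag{3.14}$$
If not, then along some subsequence $U_n(z)\to0$ in probability for every $z$. Along a further subsequence, Lemma 3.8 holds almost surely with $U=0$.

Take $\psi=-\Psi$ and $M=F(H)H^{-1}$, so that $M:H=dF(H)$. Since $c_*>0$, (3.12) becomes
$$\int\{F(\chi H-\nabla^2\Psi)-F(\chi H)\}\le0.$$
The integrand vanishes outside the support of $\Psi$. Letting $K\to\infty$ gives $\int\{\lambda-F(H)\}\le0$.

The arithmetic–geometric mean inequality gives $F(H)\le\lambda+\Delta\Psi/d$, and $\int\Delta\Psi=0$. Equality must therefore hold everywhere, so $\nabla^2\Psi$ is everywhere a multiple of $I$. Then
$$\int(\Delta\Psi)^2=\int|\nabla^2\Psi|^2=d^{-1}\int(\Delta\Psi)^2,$$
which forces $\Psi=0$. This contradiction proves (3.14).

Finally, take $p_n=\tilde p_n(\cdot+Rz_n)$. Translation equivariance, and the fact that $|h'|$ is bounded below near $0$, complete the proof. ∎

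**Proof of Theorem 2.4.** Now (3.11) holds with $H=\lambda I$. By Lemma 3.6, it suffices to show that every limit point $U$ in Lemma 3.8 vanishes. Put
$$J_0=\int\chi U^2,\qquad J_1=\int\chi|\nabla U|^2.$$
Constants below may depend on $c_*$ and $\lambda$, but not on $K$ or $\tau$.

We have $|A/\chi-\lambda I|\le C(|U|+|\nabla U|)/K$. Taylor's formula gives
$$F(A)\ge d^{-1}\operatorname{tr}A-CK^{-2}\chi(U^2+|\nabla U|^2).$$
Since $A=\chi\mu-\nabla^2(\chi U)$, we also have $\int\operatorname{tr}A=\int\chi\,I:d\mu$. So (3.12) with $\psi=0$ yields
$$J_0\le\frac{c_*}d\int\chi\,(M-I):d\mu+CK^{-2}(J_0+J_1).\tag{3.15}$$
We choose $M$ so that the first term absorbs the multiple of $J_1$.

Let $V$ be the bounded solution of $V-\Delta V=U$. Since $U$ is bounded and Lipschitz, $\nabla^2V$ is bounded and continuous by the Schauder estimates. For large $K$,
$$\int\chi\,(|\nabla V|^2+|\nabla^2V|^2)\le CJ_0,\qquad\int\chi\,|\nabla^3V|^2\le CJ_1.\tag{3.16}$$
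To see the first bound, apply $\|f\|_{H^2}\le C\|f-\Delta f\|_2$ to $f=\chi^{1/2}V$. The terms containing derivatives of $\chi^{1/2}$ are at most $CK^{-1}\|f\|_{H^1}$ and can be absorbed. The second bound follows by applying the same argument to $\nabla V$.

For small $\tau>0$, put
$$S=-\tau\,(\nabla^2V-d^{-1}\Delta V\,I),\qquad M=\frac{I+S}{F(I+S)}.$$
Since $\operatorname{tr}S=0$, we have $M-I\preceq S+C|S|^2I$. Moreover,
$$\operatorname{div}S=-\tau(1-1/d)\nabla\Delta V=\tau(1-1/d)(\nabla U-\nabla V).$$
Integration by parts, justified by mollifying $U$, and (3.16) give
$$\int\chi\,S:d\mu=-\int\operatorname{div}(\chi S)\cdot\nabla U\le-\tau(1-1/d)J_1+C\tau\sqrt{J_0J_1}\le-\frac\tau2J_1+C\tau J_0.$$
Similarly, since $|S|\le C\tau$,
$$\int\chi|S|^2\,I:d\mu=\lambda d\int\chi|S|^2-\int\nabla(\chi|S|^2)\cdot\nabla U\le C\tau^2(J_0+J_1).$$
As $\mu\succeq0$, substituting these bounds into (3.15) gives
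$$J_0+c\tau J_1\le C\tau J_0+C(\tau^2+K^{-2})(J_0+J_1).$$
Choose $\tau$ small and then $K$ large. It follows that $J_0=0$, and hence $U=0$. ∎
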